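\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Universality for random matrices with an arbitrary external source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Hermitian random matrices with density proportional to $e^{-n\Tr(V(M)-AM)}$, where $A$ is any source of bounded norm and $V$ is any superlinear potential with locally Lipschitz derivative. The correlation kernel converges to the sine kernel at every point where the limiting density is positive, and to the Airy kernel at every regular edge near which $V$ is $C^3$. We need no convexity or analyticity of $V$, no smallness of $A$, and no condition on the number of cuts. For the equi-spaced source the Airy limit holds at every square-root edge. The proofs combine loop equations with a concentration inequality valid for all polynomial ensembles.
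\end{abstract}

\section{Introduction}

\paragraph{The model}
Let $M$ be an $n\times n$ Hermitian matrix with law
\begin{equation}\label{model}
\frac1{Z_n}\exp\bigl(-n\Tr[V(M)-AM]\bigr)\,dM,
\end{equation}
where $A=A_n$ is a deterministic Hermitian matrix with eigenvalues $a_1,\dots,a_n$. Our standing assumptions are
\begin{equation}\label{hyp}
V'\text{ is locally Lipschitz},\qquad \lim_{|x|\to\infty}\frac{V(x)}{|x|}=\infty,\qquad a_0:=\sup_n\|A_n\|<\infty .
\end{equation}

The model goes back to Br\'ezin and Hikami \cite{BrH} and to Zinn-Justin, who argued non-rigorously that its bulk correlations are universal for general $V$ and $A$ \cite{ZJ}. For quadratic $V$ a double contour integral gives bulk and edge universality with general sources \cite{J,S1,S2,CP}. For other potentials, the rigorous results known to us restrict the source. They concern sources with two distinct eigenvalues \cite{BDK,MS}, sources of small rank \cite{BW,BBLP}, and sources of small norm when $V$ is smooth and strongly convex \cite{FG}. Closest to this paper is the work of Claeys and Wang \cite{CW}. Building on \cite{CW0}, they obtained the sine and Airy kernels for the equi-spaced source $a_j=(j-1)/n$ with $V$ real analytic and strongly convex. Log-gases with a related extra pair interaction are treated, also under convexity, in \cite{GV,KV}.

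\paragraph{Polynomial ensembles}
Write $\Delta(\lambda)=\prod_{i<j}(\lambda_j-\lambda_i)$. A polynomial ensemble is a probability density on $\R^n$ of the form
\begin{equation}\label{PE}
\frac1{n!}\Delta(\lambda)\det\bigl(f_{j-1}(\lambda_i)\bigr)_{i,j=1}^n,
\end{equation}
where the $f_j$ are real functions with finite moments. After a change of basis, $\int y^kf_j(y)dy=\delta_{jk}$ for $0\le j,k<n$. The points then form a determinantal process with kernel $\mathcal K(x,y)=\sum_{j<n}x^jf_j(y)$.

\paragraph{The model as a polynomial ensemble}
The eigenvalues of $M$ have density proportional to
\begin{equation}\label{jpdf}
\Delta(\lambda)^2I(\lambda)\prod_ie^{-nV(\lambda_i)},\qquad I(\lambda)=\int_{\mathrm U(n)}e^{n\Tr(U^*AU\diag(\lambda))}dU .
\end{equation}
By the Harish-Chandra--Itzykson--Zuber formula this has the form \eqref{PE}. The $f_j$ span the same space as the functions $e^{na_jy-nV(y)}$, with powers of $y$ inserted for repeated $a_j$. As in \cite{CW}, we use the correlation kernel
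\[
K_n(x,y)=e^{-nV(x)/2}\,\mathcal K(x,y)\,e^{nV(y)/2}.
\]

\paragraph{Goal of the paper}
We prove Zinn-Justin's prediction under \eqref{hyp}, together with its counterpart at the edge. This removes from the theorem of \cite{CW} the special form of the source, the convexity and the analyticity. Asymptotics of individual biorthogonal polynomials are not used.

\subsubsection*{Statement of results}

We assume that the mean empirical eigenvalue measure $\mu_n$ of $M$ converges weakly to a measure $\mu$, and we put
\[
m(z)=\int\frac{d\mu(y)}{z-y},\qquad \gamma(x)=\frac12V'(x)-\Re m(x+i0).
\]
The sequence $\mu_n$ is tight (Section \ref{s:loop}), so this assumption always holds along subsequences, to which our results apply equally. It holds along the whole sequence if the spectral distribution of $A_n$ converges. Indeed, by \cite[Theorem 1.1]{GZ} and \cite[Section 2]{G}, the large deviation rate function is then half the logarithmic energy plus a convex functional, so it has a single minimizer. We do not use this last fact.

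Brackets denote divided differences, so that $f[x,y]=(f(x)-f(y))/(x-y)$. In Section \ref{s:limit} we show that $\mu$ has a continuous density $\psi$, and that there is a compactly supported probability measure $\Pi$ on $\R^2$ such that
\begin{equation}\label{Pi}
\frac1n\Tr f(A)g(M)\to\int f(a)g(y)\,d\Pi(a,y)\quad\text{in probability}
\end{equation}
for bounded continuous $f,g$. Its first marginal $\nu$ is the limiting spectral distribution of $A_n$.

We call $b$ a (right) \emph{square-root edge} if $\psi(x)\sim\beta\sqrt{b-x}$ as $x\nearrow b$, with $\beta>0$, and $\psi=0$ immediately to the right of $b$. Set $\omega=V'(b)-m(b)$. The edge is \emph{regular} if
\begin{equation}\label{reg}
\liminf_{n\to\infty}\operatorname{dist}(\omega,\operatorname{spec}A_n)>0\qquad\text{and}\qquad\kappa:=\int\frac{V'[b,y]}{(\omega-a)^3}\,d\Pi(a,y)\ne0 .
\end{equation}
The second condition follows from the first when $\omega$ lies outside the convex hull of $\supp\nu$; see the proof of Lemma \ref{l:centre}.

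\begin{theorem}\label{main}
Assume \eqref{hyp} and $\mu_n\to\mu$. Then $\mu$ has a continuous density $\psi$, and the following limits hold uniformly for $\xi,\eta$ in compact subsets of $\R$.

(a) Uniformly for $x^*$ in compact subsets of $\{\psi>0\}$,
\begin{equation}\label{sine}
\lim_{n\to\infty}\frac{e^{\gamma(x^*)(\xi-\eta)/\psi(x^*)}}{n\psi(x^*)}K_n\Bigl(x^*+\frac{\xi}{n\psi(x^*)},x^*+\frac{\eta}{n\psi(x^*)}\Bigr)=\frac{\sin\pi(\xi-\eta)}{\pi(\xi-\eta)} .
\end{equation}

(b) Let $b$ be a regular edge near which $V$ is $C^3$, and let $\ell=(\pi\beta n)^{-2/3}$. There are real sequences $b_n\to b$ and $\gamma_n\to\gamma(b)$ such that
\begin{equation}\label{airy}
\lim_{n\to\infty}\ell\,e^{n\ell\gamma_n(\xi-\eta)}K_n(b_n+\ell\xi,b_n+\ell\eta)=\frac{\Ai(\xi)\Ai'(\eta)-\Ai'(\xi)\Ai(\eta)}{\xi-\eta}.
\end{equation}
\end{theorem}

The centring has to depend on $n$, because the spectrum of $A_n$ may converge arbitrarily slowly. The first condition in \eqref{reg} cannot be dropped: already for quadratic $V$, one eigenvalue of $A$ at $\omega$ changes the limit \cite{P}. Neither issue arises for the equi-spaced source.

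\begin{theorem}\label{equi}
Let $a_j=(j-1)/n$ and let $V$ satisfy \eqref{hyp}. Then $\mu_n$ converges to the minimizer $\mu$ of
\begin{equation}\label{energy}
-\frac12\iint\log\bigl|(x-y)(e^x-e^y)\bigr|\,d\mu(x)d\mu(y)+\int V\,d\mu ,
\end{equation}
so that \eqref{sine} holds. The limit \eqref{airy} holds with $b_n=b$ and $\gamma_n=\gamma(b)$ at every square-root edge near which $V$ is $C^3$, whether or not it is regular.
\end{theorem}

Left edges are handled by replacing $(M,A,V(x))$ with $(-M,-A,V(-x))$; the proof of Theorem \ref{equi} applies equally to $-A$. Theorem \ref{equi} therefore contains \cite[Theorem 1.1]{CW}, whose conjugating function has derivative $\gamma$ on $\supp\mu$. (The bulk limit there is printed with $\pi\psi(x^*)$ in place of $\psi(x^*)$. Taking $\xi=\eta$ shows that the factor $\pi$ should be absent.)

For convex $V$, regularity can be checked from the data.

\begin{prop}\label{convex}
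In the setting of Theorem \ref{main}, let $V\in C^3$ with $V''\ge c>0$. Suppose that the largest eigenvalue of $A_n$ tends to $a_+=\max\supp\nu$ and that $1/c<\int(a_+-a)^{-2}d\nu(a)\le\infty$. Then $\max\supp\mu$ is a regular square-root edge.
\end{prop}

We make no claim about other zeros of $\psi$, such as cusps, or about edges with $\kappa=0$ for a general source.

\subsubsection*{Outline and heuristics of the proofs}

Section \ref{s:prelim} contains the tools. The first is that in every polynomial ensemble, $\sum_i(z-\lambda_i)^{-1}$ has variance at most $(2\Im z)^{-2}$. We derive this from a determinantal identity of Akemann, Strahov and W\"urfel \cite{ASW}; see also \cite{BOS}. It gives concentration down to the microscopic scale with no condition on $V$ or $A$.

The second tool reduces convergence of the kernel to two approximate differential equations for the mean ratio of two characteristic polynomials. The idea of identifying local limits through such equations is due to Bourgade and Huang \cite{BH}; finite-$n$ versions of the equations appear in \cite{DL}. We need only the simplest case, which we solve directly.

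It remains to check these equations, starting from matrix loop equations of the kind used for the spectral curve of \eqref{model} \cite{EO}. At an edge (Section \ref{s:airy}) we expand in powers of $(\omega-A)^{-1}$. The coefficients are random, but the variance bound forces them to concentrate. In the bulk (Section \ref{s:sine}) we use that the force exerted by the source on $\lambda_i$ is increasing in $\lambda_i$ and has summable difference quotients, which makes it locally constant. Section \ref{s:equi} locates the edges for the equi-spaced source.

\section{Characteristic polynomials and the limiting measure}\label{s:prelim}

We write $\av{T}=n^{-1}\Tr T$ and
\[
P(z)=\prod_i(z-\lambda_i),\quad G(z)=(z-M)^{-1},\quad s(z)=\av{G(z)},\quad m_n(z)=\E s(z).
\]
The $L^p$ norm of a random variable is $\|\cdot\|_p$, and $\C^+$ is the upper half-plane. Constants $C$ do not depend on $n$.

\subsection{Concentration in polynomial ensembles}

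Consider any ensemble \eqref{PE}, and let $F(z,w)=\E[P(z)/P(w)]$ for $w\notin\R$. Then
\begin{gather}
F(z,w)=1+(z-w)\int\frac{\mathcal K(z,y)}{w-y}\,dy,\label{FK}\\
\det\Bigl(\frac1{z_i-w_j}\Bigr)_{i,j=1}^k\ \E\prod_{i=1}^k\frac{P(z_i)}{P(w_i)}=\det\Bigl(\frac{F(z_i,w_j)}{z_i-w_j}\Bigr)_{i,j=1}^k.\label{Gia}
\end{gather}
These identities are known \cite{ASW}, and the proof is short. Take the determinant with rows $(1,t,\dots,t^{n-1},\frac1{w_1-t},\dots,\frac1{w_k-t})$ for $t=\lambda_1,\dots,\lambda_n,z_1,\dots,z_k$. The error in interpolating $1/(w-t)$ at the $\lambda_i$ is $P(t)/(P(w)(w-t))$. Hence a Schur complement evaluates the determinant as $\Delta(\lambda)\det\frac{P(z_i)}{P(w_j)(w_j-z_i)}$. By antisymmetry, integrating it against $\frac1{n!}\det(f_{j-1}(\lambda_i))$ amounts to integrating row $i$ against $f_{i-1}$ for each $i\le n$. This turns the upper left block into the identity. A second Schur complement gives $\det\bigl(\frac1{w_j-z_i}-\int\frac{\mathcal K(z_i,y)}{w_j-y}dy\bigr)$, and both identities follow.

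\begin{lemma}\label{conc}
Let $X=P'/P$ and $\alpha=|z-\bar w|^2/(4\Im z\Im w)$. For every polynomial ensemble and all $z,w\in\C^+$:

(a) $\E|X(z)-\E X(z)|^2\le(2\Im z)^{-2}$;

(b) $\|P(z)/P(w)\|_2\le\alpha^2\exp\bigl(\Re\int_w^z\E X\bigr)$;

(c) $\E\exp\bigl(p\Im z\,|X(z)-\E X(z)|\bigr)\le C_p$ for every $p>0$, where $C_p$ depends only on $p$.
\end{lemma}

\begin{proof}
Put $\chi=\frac{(z_1-w_1)(z_2-w_2)}{(z_1-w_2)(z_2-w_1)}$. For $k=2$, \eqref{Gia} reads
\begin{equation}\label{two}
(1-\chi)\,\E\frac{P(z_1)P(z_2)}{P(w_1)P(w_2)}=F(z_1,w_1)F(z_2,w_2)-\chi F(z_1,w_2)F(z_2,w_1).
\end{equation}
Applying $\partial_{z_1}\partial_{z_2}$ at $z_1=w_1=z$, $z_2=w_2=w$ gives, for distinct non-real $z,w$,
\begin{equation}\label{cov}
\E[X(z)X(w)]-\E X(z)\,\E X(w)=\frac{F(z,w)F(w,z)-1}{(z-w)^2}.
\end{equation}
For $w=\bar z$ the right side is $(1-|F(z,\bar z)|^2)/(2\Im z)^2$. This proves (a).

By (a), \eqref{cov} and Cauchy--Schwarz, $|F(z,w)F(w,z)|\le1+\frac{|z-w|^2}{4\Im z\Im w}=\alpha$. Next take $(z_1,w_1,z_2,w_2)=(z,w,\bar z,\bar w)$ in \eqref{two}. Then $\chi=1-1/\alpha\ge0$ and the last term is $-\chi|F(z,\bar w)|^2$. So $D=P(z)/P(w)$ satisfies $\E|D|^2\le\alpha|F(z,w)|^2$. Exchanging $z$ and $w$ and multiplying, we get $\E|D|^2\,\E|D|^{-2}\le\alpha^4$. Jensen's inequality $\E|D|^{-2}\ge e^{-2\E\log|D|}$ gives (b).

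In (c) we may take $z=i$, since affine maps preserve the class \eqref{PE}. Identity \eqref{Gia} remains true if $P$ is replaced throughout by $\tilde P(z)=P(z)\exp(-\E\sum_j\log(z-\lambda_j))$. By (b) and $|\tilde P(\bar z)|=|\tilde P(z)|$, the mean of $\tilde P(z)/\tilde P(w)$ is bounded by an absolute constant for $z,w$ within distance $3/4$ of $\{i,-i\}$. Let the $2k$ variables in \eqref{Gia} run over circles centred at $i$ or $-i$ with distinct fixed radii in $(1/2,3/4)$. There the mean product is bounded in terms of $k$ alone. By the maximum principle the bound persists inside the circles. Choosing the variables in conjugate pairs gives $\E|\tilde P(z)/\tilde P(i)|^{\pm2k}\le C_k$ for $|z-i|\le1/2$ and every $k$. Finally, $|X(i)-\E X(i)|$ is at most four times the average of $\bigl|\log|\tilde P(z)/\tilde P(i)|\bigr|$ over $|z-i|=1/2$. Jensen's inequality gives (c).
\end{proof}

\subsection{A criterion for convergence of the kernel}

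We return to \eqref{model}. Let $E,\sigma\in\R$ and $\ell>0$ depend on $n$, with $E$ bounded and $n\ell^2\to0$. Put $x_j=(\lambda_j-E)/\ell$ and
\[
S(z)=n\ell\bigl(s(E+\ell z)-\sigma\bigr)=\sum_j\frac1{z-x_j}-n\ell\sigma,\qquad D=D(z,w)=e^{-n\ell\sigma(z-w)}\prod_j\frac{z-x_j}{w-x_j}.
\]

\begin{prop}\label{crit}
Let $Q(z)=-\rho^2$ with $\rho>0$, or let $Q(z)=z$. Suppose that $\E S(z_0)$ is bounded for some $z_0\in\C^+$, and that for all distinct $z,w\in\C^+$
\begin{equation}\label{approx}
\begin{aligned}
\E\bigl[D\,(S(z)^2-Q(z)+S'(z)-S[z,w])\bigr]&\to0,\\
\E\bigl[D\,(S(w)^2-Q(w)-S'(w)+S[z,w])\bigr]&\to0.
\end{aligned}
\end{equation}
Then $\ell e^{n\ell(V'(E)/2-\sigma)(\xi-\eta)}K_n(E+\ell\xi,E+\ell\eta)$ converges locally uniformly on $\R^2$. The limit is $\frac{\sin\rho(\xi-\eta)}{\pi(\xi-\eta)}$ in the first case and the Airy kernel in the second.
\end{prop}

\begin{proof}
\emph{Step 1: moments.} Since $-\E S$ maps $\C^+$ to itself and is bounded at $z_0$, we have $|\E S(w)|\le C/\Im w$ on bounded subsets of $\C^+$. By Lemma \ref{conc}(c) for the points $x_j$, each $\E e^{p|S|}$ is locally bounded on $\C^+$, uniformly in $n$. Now $D=\exp\int_w^zS$ for $z,w\in\C^+$, and $|D|$ is an increasing function of $|\Im z|$. So $D$ is locally bounded in every $L^p$ on $\C\times\C^+$, and the functions $F_n=\E D$ form a normal family there. Let $F$ be a subsequential limit. By \eqref{approx},
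\begin{equation}\label{PDE}
F_{zz}-Q(z)F=\frac{F_z+F_w}{z-w},\qquad F_{ww}-Q(w)F=-\frac{F_z+F_w}{z-w}.
\end{equation}
Also $F(w,w)=1$ and $|F(\bar w,w)|\le1$.

\emph{Step 2: identification of $F$.} Adding the two equations and letting $z\to w$ shows that $\E S(w)^2\to Q(w)$. Let $\mathsf m(w)=F_z(w,w)=\lim\E S(w)$. By Lemma \ref{conc}(a),
\begin{equation}\label{mm}
\Im\mathsf m(w)\le0,\qquad|\mathsf m(w)^2-Q(w)|\le(2\Im w)^{-2}.
\end{equation}
Off the diagonal, \eqref{PDE} expresses both partial derivatives of the vector $(F,F_z,F_w,F_{zw})$ linearly in that vector. So the space of analytic solutions has dimension at most four.

If $Q=-\rho^2$, substitution gives four independent solutions, and hence
\[
F=c_1e^{-i\rho(z-w)}+c_2e^{i\rho(z-w)}+(z-w)\bigl(c_3e^{i\rho(z+w)}+c_4e^{-i\rho(z+w)}\bigr),\qquad c_1+c_2=1.
\]
By \eqref{mm}, $\mathsf m(it)\to-i\rho$ as $t\to\infty$, which forces $c_4=c_2=0$. Then $|F(-it,it)|\le1$ forces $c_3=0$.

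If $Q(z)=z$, let $y_1=\Ai$ and $y_2=\pi(\Bi-i\Ai)$, so that $y_1y_2'-y_1'y_2=1$. For $0\le\arg w\le\pi/2$,
\[
y_1(w)\sim\tfrac1{2\sqrt\pi}w^{-1/4}e^{-\frac23w^{3/2}},\qquad y_2(w)\sim\sqrt\pi\,w^{-1/4}e^{\frac23w^{3/2}}.
\]
The four functions $F^{jk}=y_j(z)y_k'(w)-y_j'(z)y_k(w)$ solve \eqref{PDE}. They are independent because $(\partial_z+\partial_w)F^{jk}=(w-z)y_j(z)y_k(w)$. Writing $F=\sum c_{jk}F^{jk}$, we find $c_{12}-c_{21}=1$ and $\mathsf m'=-\sum c_{jk}y_jy_k$. By \eqref{mm}, $\mathsf m'$ grows at most polynomially on the rays $\arg w=\pi/6$ and $\arg w=\pi/2$, so $c_{22}=c_{11}=0$. Then $\mathsf m(it)\sim-\sqrt{it}$ gives $c_{12}+c_{21}=1$, so $F=F^{12}$.

In both cases the whole sequence $F_n$ converges and $F$ is entire. For real $\xi,\eta$, the function $-\Im F(\xi,\eta)/(\pi(\xi-\eta))$ is the asserted limit kernel.

\emph{Step 3: weak convergence.} Put $\hat K(\xi,\eta)=\ell e^{-n\ell\sigma(\xi-\eta)}\mathcal K(E+\ell\xi,E+\ell\eta)$. Fix $\xi\in\R$. By \eqref{FK}, $\Im F_n(\xi,\eta+i0)=-\pi(\xi-\eta)\hat K(\xi,\eta)$. By Lemma \ref{conc}(b) and Step 1,
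\[
|F_n(\xi,w)|\le\|D(\xi+i,w)\|_2\le C(\Im w)^{-C}
\]
for bounded $w\in\C^+$. Primitives of $F_n(\xi,\cdot)$ of a sufficiently high order therefore converge locally uniformly up to the real axis. So the boundary values converge as distributions in $\eta$.

\emph{Step 4: uniform convergence.} The function $\varrho(y)=n(V(E+\ell y)-V(E)-V'(E)\ell y)$ tends to zero locally uniformly. The kernel in the statement is $\hat K(\xi,\eta)e^{(\varrho(\eta)-\varrho(\xi))/2}$. By Step 3 and Montel's theorem, it suffices to show that the entire functions $\tilde K(x,y)=e^{\varrho(y)}\hat K(x,y)$ are locally bounded on $\C^2$.

Let $\phi(y)=e^{-n\ell\sigma y}\prod_{j\ge2}(y-x_j)$. By \eqref{jpdf}, the joint density of the $x_j$ at $(y,x_2,\dots,x_n)$ is $\phi(y)^2J(y)e^{-\varrho(y)}$. Here $J$ is the Laplace transform of a positive compactly supported measure depending on $x_2,\dots,x_n$. Expanding both determinants in \eqref{PE} along the first row gives
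\[
\tilde K(x,y)=n\int\phi(x)\phi(y)J(y)\,dx_2\cdots dx_n .
\]
Let $|x|,|y|\le N$. We have $|J(y)|\le J(\Re y)$, and $J$ is convex on $\R$. Hence $|J(y)|\le\min_{\mathcal I}J$, where $\mathcal I$ is one of $[N,N+1]$ and $[-N-1,-N]$. For real $u$,
\[
\log\Bigl|\frac{x-u}{i-u}\Bigr|\le\Re\frac{x-i}{i-u}+\frac C{1+u^2},\qquad
\int_{\mathcal I}\log\Bigl|\frac{t-u}{i-u}\Bigr|dt\ge\int_{\mathcal I}\Re\frac{t-i}{i-u}\,dt-\frac C{1+u^2}.
\]
Sum over $u=x_2,\dots,x_n$, and put $\Theta=|\phi'(i)/\phi(i)|\ge\sum_{j\ge2}(1+x_j^2)^{-1}$. We get $|\phi(x)|\le|\phi(i)|e^{C\Theta}$ and, by Jensen's inequality, $\int_{\mathcal I}\phi^2\ge|\phi(i)|^2e^{-C\Theta}$. Thus
\[
|\phi(x)\phi(y)J(y)|\le e^{C\Theta}\int_{-N-1}^{N+1}\phi(t)^2J(t)\,dt .
\]
Since $\Theta\le|S(i)|+1$ and $\#\{j:|x_j|\le N+1\}\le C|S(i)|$, it follows that $|\tilde K(x,y)|\le C\,\E\bigl[|S(i)|e^{C|S(i)|}\bigr]$. This is bounded by Step 1.
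\end{proof}

\subsection{Loop equations}\label{s:loop}

We first truncate $V$. We have $|\partial_1\log I|\le na_0$ and
\[
\log|t-y|-\tfrac12\int_{-1}^1\log|u-y|\,du\le C+\log(1+|t|).
\]
By Jensen's inequality on $[-1,1]$, the conditional density of $\lambda_1$ given the other eigenvalues is at most $\exp n(C+2\log(1+|t|)+a_0|t|-V(t))$. Choose $C_0$ with $V(t)>(a_0+3)|t|-C_0$. Then for any large fixed $r$, all eigenvalues lie in $[-r,r]$ with probability $1-O(e^{-n})$.

Modify $V$ outside $[-r-1,r+1]$, keeping this lower bound, so that $V'$ becomes bounded and Lipschitz. The law of $M$ changes by $O(e^{-n})$ in total variation. This affects neither $\mu$, nor \eqref{Pi}, nor the boundedness of $\E S(z_0)$. It does not affect \eqref{approx} either, because by Step 1 the variables there are bounded in $L^2$ under both laws. \emph{From now on $V'$ is bounded and Lipschitz.}

For a deterministic matrix $T$ define
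\[
g_T(z)=\av{TG(z)},\qquad L_T(z)=\av{T\,(V'(M)-A-s(z))\,G(z)}.
\]

\begin{lemma}\label{loop}
For $z,w\in\C^+$ we have $\E L_T(z)=0$ and
\begin{gather}
\|L_T(z)\|_2\le C\|T\|\,\frac{\Im z+\|\Im s(z)\|_2}{n\Im z},\label{L2}\\
\begin{aligned}
\E\Bigl[\frac{P(z)}{P(w)}\bigl(nL_T(z)-g_T'(z)+g_T[z,w]\bigr)\Bigr]&=0,\\
\E\Bigl[\frac{P(z)}{P(w)}\bigl(nL_T(w)+g_T'(w)-g_T[z,w]\bigr)\Bigr]&=0.
\end{aligned}\label{tilt}
\end{gather}
\end{lemma}

\begin{proof}
Let $(e_\alpha)$ be an orthonormal basis of the Hermitian matrices, and let $\mathcal H=n\Tr(V(M)-AM)$. For a complex vector field $Y=\sum Y_\alpha e_\alpha$, put $\delta Y=\sum(Y_\alpha\partial_\alpha\mathcal H-\partial_\alpha Y_\alpha)$. Integration by parts gives $\E[\Phi\,\delta Y]=\E\sum Y_\alpha\partial_\alpha\Phi$.

For $Y=G(z)T$ we have $\partial_\alpha Y=Ge_\alpha GT$. Since $\sum e_\alpha Be_\alpha=(\Tr B)\one$, this gives $\delta Y=n^2L_T(z)$. Taking $\Phi=1$ shows $\E L_T=0$. The function $\Phi=P(z)/P(w)$ has gradient $\Phi\,(G(w)-G(z))$, and $G(z)G(w)=-G[z,w]$. This yields \eqref{tilt}.

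Taking $\Phi=\overline{\delta Y}$ and integrating by parts once more gives
\[
\E|\delta Y|^2=\E\sum_{\alpha,\alpha'}\bigl(\partial_\alpha\partial_{\alpha'}\mathcal H\;Y_\alpha\bar Y_{\alpha'}+\partial_{\alpha'}Y_\alpha\,\partial_\alpha\bar Y_{\alpha'}\bigr)\le\|T\|^2\,\E\bigl[Cn\Tr GG^*+(\Tr GG^*)^2\bigr].
\]
Here we used that $M\mapsto V'(M)$ is Lipschitz in the Hilbert--Schmidt norm. As $\Tr GG^*=n|\Im s|/\Im z$, \eqref{L2} follows.
\end{proof}

Write $M=U\diag(\lambda)U^*$. Put $\tau_i(T)=\E[(U^*TU)_{ii}\mid\lambda]$ and $\tau_i=\tau_i(A)=n^{-1}\partial_i\log I$. Then
\begin{equation}\label{cond}
\E[g_T(z)\mid\lambda]=\frac1n\sum_j\frac{\tau_j(T)}{z-\lambda_j},\qquad\E[L_\one(z)\mid\lambda]=\frac1n\sum_j\frac{V'(\lambda_j)-\tau_j}{z-\lambda_j}-s(z)^2 .
\end{equation}

\begin{lemma}\label{dini}
If $\lambda_i<\lambda_j$ then $\tau_i\le\tau_j$. For every $i$ and $T$,
\[
\frac1n\sum_{j\ne i}\frac{|\tau_i(T)-\tau_j(T)|}{|\lambda_i-\lambda_j|}\le a_0\|T\| .
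\]
\end{lemma}

\begin{proof}
Let $B=U^*AU$ and $\tilde T=U^*TU$. Invariance of Haar measure under $U\mapsto Ue^{\epsilon Y}$ gives
\[
\E\bigl[\tilde TY-Y\tilde T+n\tilde T\Tr\bigl((BY-YB)\diag(\lambda)\bigr)\bigm|\lambda\bigr]=0
\]
for anti-Hermitian $Y$, and so for all $Y$ by linearity. Let $Y$ be the $(i,j)$ matrix unit and read off the $(i,j)$ entry:
\[
\tau_i(T)-\tau_j(T)=n(\lambda_i-\lambda_j)\,\E[\tilde T_{ij}B_{ji}\mid\lambda].
\]
For $T=A$ the last expectation is non-negative. In general $\sum_j|\tilde T_{ij}B_{ji}|\le a_0\|T\|$.
\end{proof}

\begin{cor}\label{apriori}
Let $t=\Im z$ and let $nt$ be bounded below. Then $\|s(z)\|_p\le C_p$ and
\[
\bigl|\E[(s(z)-m_n(z))g_T(z)]\bigr|\le C\|T\|/(nt).
\]
If moreover $t\le1/2$, then $\|\av{|G(z)|}\|_p\le C_p\log(1/t)$.
\end{cor}

\begin{proof}
Let $\lambda_i$ be the eigenvalue nearest to $\Re z$, so that $|z-\lambda_j|\ge|\lambda_i-\lambda_j|/2$. By \eqref{cond} and Lemma \ref{dini},
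\[
\E[g_T\mid\lambda]=\tau_i(T)s+O(\|T\|),\qquad \E[L_\one\mid\lambda]=(V'(\lambda_i)-\tau_i)s-s^2+O(1).
\]
Now $\E L_\one=0$ and Lemma \ref{conc}(a) give $|m_n|^2\le C(1+|m_n|)$. The first two bounds follow from Lemma \ref{conc}. For the third, use $\av{|G(z)|}\le C+C\int_t^1|\Im s(\Re z+iu)|\,du/u$.
\end{proof}

In particular $m$ is bounded on $\C^+$, so $\mu$ has a bounded density.

\begin{cor}\label{suff}
Suppose that $\E S(z_0)$ is bounded. Suppose also that there are deterministic matrices $T=T_n$, random variables $W_n$ and a constant $\kappa\ne0$ such that
\begin{equation}\label{check}
\begin{aligned}
(n\ell)^2\,\E[L_T(E+\ell z)\mid\lambda]&=-\kappa\,(S(z)^2-Q(z))+o(1),\\
n\ell\,g_T(E+\ell z)&=W_n+\kappa S(z)+o(1)
\end{aligned}
\end{equation}
in $L^{3/2}$, locally uniformly for $z\in\C^+$. Then the conclusion of Proposition \ref{crit} holds.
\end{cor}

\begin{proof}
The second relation may be differentiated, by Cauchy's formula. Insert both relations in \eqref{tilt}, multiplied by $n\ell^2$. Since $D$ depends only on $\lambda$ and is bounded in $L^3$, we obtain \eqref{approx}.
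\end{proof}

\subsection{The limiting measure}\label{s:limit}

We first prove \eqref{Pi}. For fixed non-real $z$, we have $s(z)\to m(z)$ and $L_{A^k}(z)\to0$ in probability. Moreover
\[
\av{A^{k+1}G(z)}=\av{A^kV'(M)G(z)}-s(z)\av{A^kG(z)}-L_{A^k}(z).
\]
The functions $1/(z-y)$ span a dense subspace of $C_0(\R)$. By induction on $k$, $\av{A^kg(M)}$ therefore has a deterministic limit for every $g\in C_0(\R)$. The left side of \eqref{Pi} is the integral of $f(a)g(y)$ against a random probability measure, supported in $[-a_0,a_0]\times[-r,r]$ with probability tending to one. So \eqref{Pi} follows.

For real $x$ define a signed measure $q_x$ and a function $H$ by
\[
q_x(da)=\int_{y\in\R}V'[x,y]\,\Pi(da,dy),\qquad H(w,x)=w-V'(x)+\int\frac{q_x(da)}{w-a}.
\]
Since $\mu$ has no atoms, $q_x$ is well defined and continuous in $x$. For $V=x^2/2$, the relation $H=0$ is Pastur's equation.

\begin{lemma}\label{local}
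The measure $\mu$ has a continuous density $\psi$. If $\psi(x)>0$, then $m$ extends continuously from $\C^+$ to $x$, and $m_n(z)\to m(x)$ whenever $z\to x$ and $n\Im z\to\infty$. In that case $q_x\ge0$, and $w=V'(x)-m(x)$ satisfies
\begin{equation}\label{pastur}
H(w,x)=0,\qquad\int\frac{q_x(da)}{|w-a|^2}=1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $x'=\Re z$. By $\E L_{f(A)}=0$ and Corollary \ref{apriori},
\begin{equation}\label{sc}
\E\av{f(A)(V'(x')-m_n(z)-A)G(z)}=\E\av{f(A)(V'(x')-V'(M))G(z)}+O\Bigl(\frac{\|f\|_\infty}{n\Im z}\Bigr).
\end{equation}
Fix $x$. Call $m_*$ a \emph{limit value} if $m_n(z)\to m_*$ along some sequence of pairs $(n,z)$ with $z\to x$ and $n\Im z\to\infty$. Along such a sequence the right side of \eqref{sc} tends to $\int f\,dq_x$ for continuous $f$. This is because $(V'(x')-V'(y))/(z-y)$ is bounded and tends to $V'[x,y]$ locally uniformly in $y\ne x$.

Suppose $m_*$ is not real, and let $w=V'(x)-m_*\in\C^+$. Replacing $f(a)$ by $f(a)/(V'(x')-m_n(z)-a)$ gives
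\[
\E\av{f(A)G(z)}\to\int\frac{f(a)\,q_x(da)}{w-a}.
\]
For $f\ge0$ the left side has non-positive imaginary part, so $q_x\ge0$. The choice $f=1$ gives $H(w,x)=0$, whose imaginary part is the second identity in \eqref{pastur}.

If $w'\ne w$ were another root in $\C^+$, subtraction would give $\int\frac{q_x(da)}{(w-a)(w'-a)}=1$. Then $\int|\frac1{w-a}-\frac1{\bar w'-a}|^2q_x(da)=0$, which is impossible. So there is at most one non-real limit value.

Suppose there is one, $m_*$. The circle of radius $|\Im m_*|/2$ about $m_*$ contains no limit value. Hence for some $\delta>0$ and all $n$, the function $m_n$ stays at distance at least $\delta$ from this circle on the connected set $\Omega_n=\{|z-x|<\delta,\ n\Im z>1/\delta\}$. Thus $m_n(\Omega_n)$ lies entirely inside or entirely outside the circle. As $m_n(x+i\delta/2)$ converges, the same alternative holds for all large $n$. It must be the first, so $m_*$ is the only limit value.

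In all cases the limit values have a common imaginary part $-\pi\psi(x)$. They include all cluster values of $m$ at $x$. So $\Im m$ extends continuously to $\R$, and the lemma follows by Stieltjes inversion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{convex}]
Let $b=\max\supp\mu$. Since $m$ is bounded, $m(b)=\int(b-y)^{-1}d\mu(y)$ is finite. In \eqref{sc} take $z=b+it$, let $n\to\infty$, and then let $t\to0$. This gives
\begin{equation}\label{atb}
\int f(a)\frac{\omega-a}{b-y}\,d\Pi=\int f\,dq_b .
\end{equation}
As $q_b\ge c\nu$, we get $\omega\ge a_+$. For $t>0$ put $w=V'(b)-m(z)$, so that $\Re w\ge\omega$. Taking $f=1/(w-a)$ in \eqref{sc} and letting $n\to\infty$ gives
\[
\Im w=\int V'[b,y]\,(b-y)\,\frac{(b-y)\Im w+t\Re(w-a)}{|z-y|^2|w-a|^2}\,d\Pi\ \ge\ c\Im w\int\frac{(b-y)^2\,d\Pi}{|z-y|^2|w-a|^2}.
\]
By Fatou's lemma $c\int(\omega-a)^{-2}d\nu\le1$. Hence $\omega>a_+$ and $\kappa>0$, which is \eqref{reg}.

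It remains to prove the square-root behaviour. By \eqref{sc}, any cluster value $w\notin\supp\nu$ of $V'(x)-m$ at a real point $x$ satisfies $H(w,x)=0$. The cluster set at $b$ is connected and contains $\omega$, while the zeros of $H(\cdot,b)$ are isolated. So this set is $\{\omega\}$. Choose a cluster value $w(x)$ at each $x$. Then $\Im w(x)=\pi\psi(x)$ and $w(x)\to\omega$ as $x\to b$. Letting $x\to b$ in \eqref{pastur} gives $H_w(\omega,b)=0$. By \eqref{atb} this means $\int\frac{d\Pi}{(b-y)(\omega-a)}=1$, and so
\[
H_x(\omega,b)=-V''(b)+\int\frac{V''(b)-V'[b,y]}{(b-y)(\omega-a)}\,d\Pi=-\int\frac{V'[b,y]\,d\Pi}{(b-y)(\omega-a)}<0 .
\]
Taylor's formula now gives $\kappa(w(x)-\omega)^2\sim|H_x(\omega,b)|\,(x-b)$, as required.
\end{proof}

\section{Airy kernel}\label{s:airy}

Let $b$ be a square-root edge near which $V$ is $C^3$, and let $\ell=(\pi\beta n)^{-2/3}$. We prove \eqref{airy} in two cases at once:

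(i) $b$ is regular;

(ii) the source is equi-spaced, in which case we set $\kappa=1$.

\noindent The square-root behaviour enters through
\begin{equation}\label{root}
m(b+it)-m(b)=-it\int\frac{\psi(y)\,dy}{(b+it-y)(b-y)}\sim-\pi\beta\sqrt{it},\qquad t\searrow0 .
\end{equation}

Let $(E,\sigma)$ lie in a small real neighbourhood of $(b,m(b))$. Write $x=z-E$ and $u=s(z)-\sigma$. For a function $v$, let $v_1$ and $v_2$ be the matrices obtained by evaluating $v[E,y]$ and $v[E,E,y]$ at $y=M$. Then
\begin{equation}\label{taylor}
v(M)G=(v(E)+xv'(E))G-v_1-xv_2+x^2v_2G .
\end{equation}

In case (i) take $v=V'$, $R=(V'(E)-\sigma-A)^{-1}$ and $\theta=xV''(E)-u$. The matrix $R$ is deterministic, and bounded for large $n$. By \eqref{taylor},
\begin{equation}\label{LR}
L_{R^k}=\av{R^{k-1}G}+\theta\av{R^kG}-\av{R^k(v_1+xv_2-x^2v_2G)} .
\end{equation}
We put $\Lambda=L_R-\theta L_{R^2}+\theta^2L_{R^3}$ and $p_0=\sigma-\av{Rv_1}$. In $\Lambda$, the first two terms of \eqref{LR} telescope to $s+\theta^3\av{R^3G}$.

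In case (ii), $I(\lambda)$ is proportional to $\Delta(e^{\lambda})/\Delta(\lambda)$. Hence $V'(\lambda_j)-\tau_j=v(\lambda_j)$ for the random function
\[
v(y)=V'(y)-\frac1n\sum_j\chi(y-\lambda_j)+\frac1{2n},\qquad\chi(t)=\frac1{1-e^{-t}}-\frac1t .
\]
The function $\chi$ is smooth and bounded, with bounded derivatives. We put $\Lambda=\E[L_\one\mid\lambda]=\av{v(M)G}-s^2$ and $p_0=v(E)\sigma-\sigma^2-\av{v_1}$.

In both cases let $p_1=\partial_\sigma p_0$, $p_2=\frac12\partial_\sigma^2p_0$ and $p_3=\partial_Ep_0$. Explicitly, $(p_1,p_2,p_3)$ equals
\[
\bigl(1-\av{R^2v_1},\ -\av{R^3v_1},\ V''(E)\av{R^2v_1}-\av{Rv_2}\bigr)\quad\text{or}\quad\bigl(v(E)-2\sigma,\ -1,\ v'(E)\sigma-\av{v_2}\bigr).
\]
Then \eqref{taylor} and \eqref{LR} give, for $|x|\le1$,
\begin{equation}\label{exp}
\Lambda(z)=p_0+p_1u+p_2u^2+p_3x+O\bigl((|u|+|x|^{1/2})^3(1+\av{|G|})\bigr).
\end{equation}
The random variables $p_j$ are real, bounded and independent of $z$. By \eqref{Pi} they converge in probability to deterministic continuous functions $p_j^\infty(E,\sigma)$, uniformly in $(E,\sigma)$. The same is true of $\partial_Ep_1$.

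The proof of \eqref{airy} rests on two lemmas.

\begin{lemma}\label{l:centre}
There are points $(E,\sigma)=(b_n,\sigma_n)\to(b,m(b))$ at which $\E p_0=\E p_1=0$ for large $n$. At these points $p_2\to-\kappa$ and $p_3\to\kappa(\pi\beta)^2$ in probability. Moreover
\begin{equation}\label{shift}
|b_n-b|+|\sigma_n-m(b)|\le C\bigl(|\E p_0(b,m(b))|+|\E p_1(b,m(b))|\bigr).
\end{equation}
\end{lemma}

\begin{lemma}\label{l:boot}
At $(b_n,\sigma_n)$ we have $\|p_0\|_2=o(n^{-2/3})$ and $\|p_1\|_2=o(n^{-1/3})$. For a large constant $N$, also $m_n(b_n+iN\ell)-\sigma_n=O(n^{-1/3})$.
\end{lemma}

Assuming the lemmas, we apply Corollary \ref{suff} with $(E,\sigma)=(b_n,\sigma_n)$ and $Q(\zeta)=\zeta$. By Lemma \ref{l:boot}, $\E S(iN)$ is bounded. Let $z=b_n+\ell\zeta$, with $\zeta$ in a compact subset of $\C^+$. Step 1 of Proposition \ref{crit} gives $\|u\|_p=O(n^{-1/3})$, and then \eqref{L2} gives $\|L_T\|_2=O(\|T\|n^{-2/3})$. The error in \eqref{exp} is $O(n^{-1}\log n)$ in $L^2$. Since $(n\ell)^2\ell(\pi\beta)^2=1$, the two lemmas yield
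\[
(n\ell)^2\Lambda(z)=-\kappa\,(S(\zeta)^2-\zeta)+o(1)\quad\text{in }L^2 .
\]
In case (ii) this proves \eqref{check} with $T=\one$.

In case (i) we have $L_R=\Lambda+O(n^{-1})$ in $L^{3/2}$, which gives the first line of \eqref{check} with $T=R$. Inserting \eqref{LR} in $L_{R^2}-\theta L_{R^3}=O(n^{-2/3})$ gives
\[
g_R(z)=\av{R^2v_1}-p_2u+O(n^{-2/3}\log n)\quad\text{in }L^{3/2},
\]
which is the second line. Thus \eqref{airy} holds with $\gamma_n=V'(b_n)/2-\sigma_n$.

\begin{proof}[Proof of Lemma \ref{l:centre}]
Take $(E,\sigma)=(b,m(b))$ and $z=b+it$ with $t$ fixed. By \eqref{L2}, $\Lambda(z)\to0$ in probability. So \eqref{exp} gives
\[
p_0^\infty+p_1^\infty u+p_2^\infty u^2+p_3^\infty it=O\bigl(t^{3/2}\log(1/t)\bigr),\qquad u=m(b+it)-m(b).
\]
By definition $p_2^\infty=-\kappa$. Letting $t\to0$ and using \eqref{root}, we find in turn $p_0^\infty=0$, $p_1^\infty=0$ and $p_3^\infty=\kappa(\pi\beta)^2$.

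So far $\kappa\neq0$ has not been used. In case (i), $p_1^\infty=0$ says that $\int(\omega-a)^{-2}q_b(da)=1$, and $q_b=\lim_{x\nearrow b}q_x\ge0$ by Lemma \ref{local}. This shows that $\kappa\ne0$ is automatic when $\omega$ is outside the convex hull of $\supp\nu$.

The maps $(E,\sigma)\mapsto(\E p_0,\E p_1)$ converge in $C^1$ to $(p_0^\infty,p_1^\infty)$. The limit vanishes at $(b,m(b))$, where its Jacobian determinant is $2p_2^\infty p_3^\infty\ne0$. The inverse function theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:boot}]
Let $z=b_n+it$ and $u_0(t)=\E u=m_n(z)-\sigma_n$. Call $t\in[n^{-2/3},1/2]$ \emph{admissible} if $|u_0(t)|\le2\pi\beta\sqrt t$.

Let $t$ be admissible. Lemma \ref{conc}(c) gives $\|u-u_0\|_p\le C_p/(nt)\le C_p\sqrt t$. Hence $\|u\|_p\le C_p\sqrt t$ and $\|u^2-u_0^2\|_2\le C/(n\sqrt t)$. By \eqref{L2}, also $\|L_T\|_2\le C\|T\|/(n\sqrt t)$. Outside an event whose probability decays faster than any power of $n$, we have $|u-u_0|\le(\log n)/(nt)$, and in particular $\theta$ is bounded. That event is negligible, as all our variables are bounded by powers of $n$. So \eqref{exp} and Corollary \ref{apriori} give
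\begin{equation}\label{eps}
\|p_0+p_1u_0+p_2u_0^2+p_3it\|_2\le C\varepsilon(t),\qquad\varepsilon(t)=\frac{\|p_1\|_2\log n}{nt}+\frac1{n\sqrt t}+t^{3/2}\log\frac1t .
\end{equation}
Taking expectations and using Lemma \ref{l:centre},
\begin{equation}\label{mean}
|u_0^2\,\E p_2+it\,\E p_3|\le C\varepsilon(t),\qquad\frac{u_0(t)^2}{it}=(\pi\beta)^2+o(1)+O\Bigl(\frac{\varepsilon(t)}t\Bigr).
\end{equation}
Thus there is $c_0>0$ such that, for large $n$, an admissible $t$ with $\varepsilon(t)\le c_0t$ satisfies $|u_0(t)|\le\frac32\pi\beta\sqrt t$. By \eqref{root}, any small fixed $t_0$ is admissible for large $n$. By continuity, all of $[t_1,t_0]$ is admissible provided that $\varepsilon(t)\le c_0t$ on this interval.

Since $p_1$ is bounded, this applies with $t_1=n^{-7/15}$. Use the first relation in \eqref{mean} to eliminate $it$ from \eqref{eps}. With $\tilde p=p_2-p_3\E p_2/\E p_3$ we obtain
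\[
\|p_0+p_1u_0(t)+\tilde p\,u_0(t)^2\|_2\le C\varepsilon(t_1),\qquad t=t_1,\ 4t_1,\ 9t_1 .
\]
By \eqref{mean}, the three values of $|u_0(t)|/\sqrt{t_1}$ tend to $\pi\beta$, $2\pi\beta$ and $3\pi\beta$. Inverting a Vandermonde matrix gives
\[
\|p_0\|_2+n^{-7/30}\|p_1\|_2\le C\varepsilon(t_1)\le C\bigl(n^{-8/15}\|p_1\|_2+n^{-7/10}\bigr)\log n .
\]
The term with $p_1$ on the right can be absorbed on the left. So $\|p_0\|_2\le Cn^{-7/10}\log n$ and $\|p_1\|_2\le Cn^{-7/15}\log n$, which proves the first two claims.

With this bound on $p_1$, we have $\varepsilon(t)\le c_0t$ on all of $[N\ell,t_0]$ once $N$ and $n$ are large. So $N\ell$ is admissible, which is the last claim.
\end{proof}

\section{Sine kernel}\label{s:sine}

Let $\psi(x^*)>0$ and let $E=E_n\to x^*$. Take $\ell=1/n$ and write $m(x^*)=m_*=\sigma-i\rho$, so that $\rho=\pi\psi(x^*)$. Recall that $x_j=n(\lambda_j-E)$, and let $k$ be the index minimizing $|x_k|$. Put
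\[
h_j=V'(\lambda_j)-\tau_j,\qquad c_n=h_k,\qquad d_n=-\Re\sum_j\frac{h_j-h_k}{i-x_j},\qquad\Xi=\sum_j\frac{|h_j-h_k|}{1+x_j^2}.
\]
The variables $c_n,d_n$ are real. They are bounded, by Lemma \ref{dini} and $|i-x_j|\ge|x_j-x_k|/2$. For $z$ in a compact subset of $\C^+$ we have $\frac1{z-x}-\Re\frac1{i-x}=O(\frac1{1+x^2})$. Hence \eqref{cond} becomes
\begin{equation}\label{quad}
\E[L_\one(E+z/n)\mid\lambda]=-s^2+c_ns-d_n+O(\Xi),\qquad s=s(E+z/n)=\sigma+S(z).
\end{equation}

\begin{lemma}\label{l:Xi}
$\Xi\to0$ in $L^2$.
\end{lemma}

\begin{lemma}\label{l:cd}
$c_n\to2\sigma$ and $d_n\to\sigma^2+\rho^2$ in probability.
\end{lemma}

By Corollary \ref{apriori}, $S$ is locally bounded in every $L^p$. The two lemmas therefore turn the right side of \eqref{quad} into $-(S(z)^2+\rho^2)+o(1)$ in $L^2$. This is \eqref{check} with $T=\one$, $\kappa=1$ and $Q=-\rho^2$. Corollary \ref{suff} gives \eqref{sine} after $\xi$ and $\eta$ are divided by $\psi(x^*)$. Uniformity in $x^*$ follows because the sequence $E_n\to x^*$ was arbitrary and $\psi,\gamma$ are continuous on $\{\psi>0\}$. This completes the proof of Theorem \ref{main}, up to the two lemmas.

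\begin{proof}[Proof of Lemma \ref{l:Xi}]
Let $Y(t)=|\Im s(E+it/n)|=\sum_jt/(t^2+x_j^2)$. It is bounded in every $L^p$, uniformly for $t\ge1$. Since $\Xi\le CY(1)$, convergence in probability suffices.

Fix $N\ge1$. Let $\Omega$ be the oscillation of $\tau_j$ over $\{j:|x_j|\le N\}$, with $\Omega=0$ if this set is empty. If it is not empty it contains $k$. Splitting the sum at $|x_j|=N$ gives
\[
\Xi\le(\Omega+CN/n)\,Y(1)+CY(N)/N .
\]
It is thus enough to show that $\Omega\to0$ in probability for each $N$.

Let $x_{j_-}$ and $x_{j_+}$ be the smallest and largest points in $[-N,N]$. If $x_j>N$, monotonicity gives $\tau_j-\tau_{j_-}\ge\Omega$, while $x_j-x_{j_-}\le2x_j$. The same argument applies to $x_j<-N$ with $j_+$. Lemma \ref{dini} at $i=j_\pm$ therefore gives
\[
\Omega\sum_{|x_j|>N}\frac1{|x_j|}\le4a_0^2 .
\]
On the other hand,
\[
\int_{n^{1/3}}^{n^{2/3}}Y(t)\frac{dt}t\le\frac\pi2\sum_{|x_j|>N}\frac1{|x_j|}+\frac{2NY(N)}{n^{1/3}} .
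\]
By Lemmas \ref{conc} and \ref{local}, $Y(t)\to\rho$ in $L^2$, uniformly over this range of $t$. So the left side divided by $\log n$ tends to $\rho/3>0$. The sum on the right thus tends to infinity in probability, and $\Omega\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:cd}]
Evaluate \eqref{quad} at $z=it$ with $t\ge1$ fixed. By \eqref{L2} and Lemmas \ref{conc} and \ref{l:Xi},
\[
\limsup_{n\to\infty}\|m_*^2-c_nm_*+d_n\|_2\le\frac Ct+C\limsup_{n\to\infty}|m_n(E+it/n)-m_*| .
\]
By Lemma \ref{local} the right side tends to zero as $t\to\infty$. The left side does not depend on $t$, so it vanishes. Since $c_n,d_n$ are real and $\Im m_*\ne0$, taking imaginary and real parts proves the lemma.
\end{proof}

\section{The equi-spaced source}\label{s:equi}

Let $a_j=(j-1)/n$. Theorem \ref{equi} follows from the next estimate.

\begin{lemma}\label{rate}
Let $\mu$ minimize \eqref{energy}. With probability $1-O(n^{-3})$, the empirical eigenvalue measure is within $C(\log n)/n$ of $\mu$ in the Wasserstein distance $W_1$.
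\end{lemma}

Indeed, the lemma gives $\mu_n\to\mu$, so Theorem \ref{main}(a) and case (ii) of Section \ref{s:airy} apply. At $(b,m(b))$, the variables $p_0$ and $p_1$ are, up to $O(1/n)$, single and double integrals of fixed bounded Lipschitz functions against the empirical measure. Their limits vanish, so their means are $O((\log n)/n)$. By \eqref{shift}, so are $b_n-b$ and $\gamma_n-\gamma(b)$. As \eqref{airy} is locally uniform, we may replace $b_n$ by $b$ and $\gamma_n$ by $\gamma(b)$.

\begin{proof}[Proof of Lemma \ref{rate}]
We adapt the classical argument for Fekete points. Put $k(t)=\log|2t\sinh(t/2)|$ and $J=[-r-1,r+1]$.

\emph{Step 1: approximate Euler--Lagrange conditions.} Given the other eigenvalues, $\lambda_i$ has density proportional to $e^{\Phi_i}$, where
\[
\Phi_i(t)=\sum_{j\ne i}k(t-\lambda_j)-nV(t)+\tfrac{n-1}2\,t .
\]
On a subinterval of $J$ of length $1/n$, $e^{\Phi_i}$ is comparable to a non-negative polynomial of degree less than $2n$. Markov's inequality for polynomials gives $\int e^{\Phi_i}\ge C^{-1}n^{-3}\max_Je^{\Phi_i}$. Hence, with probability $1-O(n^{-3})$, for all $i\ne j$,
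\begin{equation}\label{good}
|\lambda_i|\le r,\qquad|\lambda_i-\lambda_j|\ge n^{-8},\qquad\Phi_i(\lambda_i)\ge\max_J\Phi_i-7\log n .
\end{equation}
Fix a configuration satisfying \eqref{good}. Evaluating $\Phi_j$ at $\lambda_i+n^{-10}$ shows that $\Phi_j(\lambda_j)\ge\Phi_i(\lambda_i)-C\log n$. So all the $\Phi_i(\lambda_i)$ agree up to $O(\log n)$.

Let $\phi_n$ be the empirical measure convolved with a smooth bump of width $n^{-10}$. If $\lambda_i$ is the point nearest to $t\in J$, then $n(k*\phi_n(t)-V(t)+t/2)=\Phi_i(t)+O(\log n)$. If also $t\in\supp\phi_n$, then $\Phi_i(t)=\Phi_i(\lambda_i)+O(1)$. So for some number $l_n$, with $\epsilon_n=C(\log n)/n$,
\begin{equation}\label{EL}
k*\phi_n(t)-V(t)+\frac t2-l_n\quad\begin{cases}\le\epsilon_n&\text{on }J,\\ \ge-\epsilon_n&\text{on }\supp\phi_n.\end{cases}
\end{equation}

\emph{Step 2: a maximum principle.} For $\xi\neq0$ the Fourier transform of $k$ is
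\[
-\frac{\pi}{|\xi|}\bigl(1+\coth\pi|\xi|\bigr)=-\frac{2\pi}{|\xi|(1-e^{-2\pi|\xi|})}.
\]
Define
\[
\mathcal Lg(x)=\mathrm{p.v.}\!\int\bigl(g(x+t)-g(x)\bigr)h(t)\,dt,\qquad h(t)=\frac1{t^2}+\frac{4\pi^2-t^2}{(4\pi^2+t^2)^2}=\frac{16\pi^4+12\pi^2t^2}{t^2(4\pi^2+t^2)^2}>0 .
\]
This operator has symbol $-\pi|\xi|(1-e^{-2\pi|\xi|})$.

Let $\phi,\tilde\phi$ be smooth compactly supported probability densities, and let $g=k*(\phi-\tilde\phi)$. Then $g$ is bounded, $g'$ and $g''$ are integrable, and $\mathcal Lg=2\pi^2(\phi-\tilde\phi)$. Let $g_+$ be the positive part of $g-\max_{\supp\tilde\phi}g$. Then
\[
0\le2\pi^2\!\int g_+\phi=\int g_+\mathcal Lg=-\frac12\iint(g_+(x)-g_+(y))(g(x)-g(y))\,h(x-y)\,dx\,dy\le0 .
\]
So $g_+$ is constant, hence zero. By this and the symmetric argument, $\min_{\supp\phi}g\le g\le\max_{\supp\tilde\phi}g$ on $\R$.

\emph{Step 3: comparison.} Apply Step 2 to $\phi_n$ and $\phi_{n'}$, built from any two configurations of sizes $n\le n'$ that satisfy \eqref{good}. By \eqref{EL}, $|g-l_n+l_{n'}|\le2\epsilon_n$ on $\R$. Let $f$ be smooth and supported in $[-r-2,r+2]$. Then $\|\mathcal Lf\|_{L^2}\le\pi\|f'\|_{L^2}$ and $\mathcal Lf(x)=O(\|f\|_\infty x^{-4})$ at infinity, so $\|\mathcal Lf\|_{L^1}\le C\|f'\|_\infty$. Therefore
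\[
2\pi^2\Bigl|\int f\,(\phi_n-\phi_{n'})\Bigr|=\Bigl|\int(g-l_n+l_{n'})\,\mathcal Lf\Bigr|\le C\epsilon_n\|f'\|_\infty .
\]
So there is a single measure $\mu$ such that every configuration satisfying \eqref{good} is within $C\epsilon_n$ of $\mu$ in $W_1$.

Finally, $k*\phi_n-l_n$ converges uniformly, and $k*\mu$ is continuous by Lemma \ref{local}. Letting $n\to\infty$ in \eqref{EL} shows that $k*\mu(t)-V(t)+t/2$ attains its maximum over $J$ at every point of $\supp\mu$. Since $r$ can be arbitrarily large, these are the Euler--Lagrange conditions for \eqref{energy} with the original $V$. That functional is strictly convex, because the Fourier transform of $k$ is negative. So $\mu$ is its minimizer.
\end{proof}

\end{document}
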